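\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{propos}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newenvironment{defi}{\medskip\noindent{\sc Definition}. }{\medskip}
\newenvironment{notas}{\medskip\noindent{\sc Notations}. }{\medskip}
\newenvironment{remks}{\medskip\noindent{\sc Remarks}. }{\medskip}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\A{\mathbb{A}}
\def\T{\mathbb{T}}
\def\ca{{\mathcal A}}
\def\cb{{\mathcal B}}
\def\ce{{\mathcal E}}
\def\ch{{\mathcal H}}
\def\Id{{\rm Id}}

\begin{document}

\title[Transversal rigidity]{On the transversal rigidity of weak K.A.M. solutions for symplectic twist maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a continuous foliation by invariant graphs of a $C^k$ symplectic twist map, $3\le k\le\infty$, is of class $C^{k-2}$. Thus a smooth $C^0$-integrable twist map has smooth action-angle coordinates, and a choice of weak K.A.M. solutions of a smooth twist map is smooth as soon as it is differentiable in the cohomology class. Some regularity of the map is necessary: we construct a $C^0$-integrable twist map of class $C^1$ that has a Denjoy leaf.
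\end{abstract}

\maketitle

\section{Introduction and Main Results.}

A symplectic twist map of the annulus $\A=\T\times\R$ has at least one weak K.A.M. solution $u(\cdot,c)$ in each cohomology class $c\in\R$. Arnaud and Zavidovique \cite{AZ} asked how regular the function $u(\theta,c)$ can be made. They showed that a continuous choice always exists, and that this choice is $C^1$ exactly when the annulus is foliated by continuous invariant graphs. They later obtained a Lipschitz choice in general \cite{AZ2}, and proved that an invariant foliation is always $\frac12$-H\"older \cite{AZ1}.

To get action-angle coordinates, even continuous ones, they need a further hypothesis, for instance that the foliation is Lipschitz; see also \cite{AX}. This leaves two questions, the second of which is stated as open in \cite{AZ,AZ1}.
\begin{enumerate}
\item If the map is smooth, is a continuous invariant foliation automatically Lipschitz, $C^1$, or smooth?
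\item Can the dynamics on a leaf be a Denjoy counter-example?
\end{enumerate}
We answer the first question positively. The answer to the second is negative in class $C^3$ and positive in class $C^1$.

\begin{defi}
A {\em symplectic twist map} is an exact symplectic $C^1$ diffeomorphism $f$ of $\A$, isotopic to the identity, with a lift $F=(F_1,F_2)$ such that each $r\mapsto F_1(\theta,r)$ is an increasing diffeomorphism of $\R$.

An {\em invariant foliation} over an open interval $J$ is a continuous function $(\theta,c)\in\T\times J\mapsto\eta_c(\theta)$, strictly increasing in $c$, such that $\int_\T\eta_c=c$ and the graph $\Gamma_c$ of each $\eta_c$ is invariant by $f$. These graphs are the {\em leaves}. We say that $f$ is {\em $C^0$-integrable} if it has an invariant foliation whose leaves cover $\A$.
\end{defi}

Our main result is local in $c$. It assumes no closeness to an integrable map and no arithmetic condition.

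\begin{theorem}\label{Tfol}
Let $f$ be a symplectic twist map of class $C^k$, $3\le k\le\infty$, and let $\eta$ be an invariant foliation over $J$. Then $\eta$ is of class $C^{k-2}$ on $\T\times J$ and $\partial_c\eta>0$. For every $c\in J$, the $C^{k-2}$ diffeomorphism $h_c(\theta)=\int_0^\theta\partial_c\eta_c$ conjugates the dynamics on $\Gamma_c$ to a rotation.
\end{theorem}

For weak K.A.M. solutions, this yields the following strengthening of \cite[Theorems 1.3 and 1.4]{AZ}.

\begin{theorem}\label{Tkam}
Let $f$ be a symplectic twist map of class $C^k$, $3\le k\le\infty$. Let $u:\A\to\R$ be any function such that $u(0,c)=0$ and each $u(\cdot,c)$ is a weak K.A.M. solution for the class $c$. The following are equivalent:
\begin{enumerate}
\item for every $\theta$, the function $c\mapsto u(\theta,c)$ is differentiable;
\item $f$ is $C^0$-integrable;
\item $u$ and $\partial_\theta u$ are of class $C^{k-2}$.
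\end{enumerate}
In this case $\Phi(\theta,c+\partial_\theta u)=(\theta+\partial_cu,c)$ defines an area preserving homeomorphism of class $C^{k-3}$, and
$$\Phi\circ f\circ\Phi^{-1}(x,c)=(x+\rho(c),c).$$
If $k=\infty$, then $\Phi$ is a smooth exact symplectic diffeomorphism and $\rho$ is a smooth diffeomorphism of $\R$.
\end{theorem}

So, for a smooth twist map, either the Lipschitz choice of \cite{AZ2} is $C^\infty$, or no choice is differentiable in $c$. In class $C^1$, which is the setting of \cite{AZ}, the situation is different.

\begin{theorem}\label{Tden}
Arbitrarily $C^1$-close to $T(\theta,r)=(\theta+r,r)$, there exists a $C^0$-integrable symplectic twist map whose restriction to one leaf is a Denjoy counter-example with rotation number $\frac{\sqrt5-1}{2}$. This map is $C^\infty$ outside that leaf.
\end{theorem}

\begin{remks}
\begin{enumerate}
\item Twist maps without conjugate points are $C^0$-integrable \cite{CS}, so Theorem \ref{Tkam} applies to them. The analogous $C^0$-integrability of Tonelli Hamiltonians is proved in \cite{AABZ}, and the smoothness question is recorded for Finsler tori in \cite{Chen}.
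\item It was known that the rational leaves of a $C^0$-integrable map are smooth and that a generic leaf is $C^1$ \cite{Arn}. Theorem \ref{Tfol} has no analogue for a single curve: Herman \cite{Her} built Denjoy invariant curves in class $C^{3-\varepsilon}$, and Wang \cite{Wang} recently built one in class $C^\infty$.
\item For smooth convex billiards, the preprint \cite{OAI} shows that a continuous invariant foliation of a full annulus of grazing trajectories comes from an analytic family of caustics. That statement concerns billiards near the boundary, and we do not use it.
\item We do not decide whether a Denjoy leaf can occur in class $C^2$, and we do not claim that the loss of two derivatives is optimal. For analytic maps we only obtain a $C^\infty$ foliation.
\end{enumerate}
\end{remks}

The proof of Theorem \ref{Tfol} descends from Hopf's integration of the Riccati equation \cite{Hopf}, adapted to Newton equations in \cite{BP}. We use an identity of Pestov type (see \cite{PSU}). The new point is to apply it to functions with logarithmic singularities along finitely many leaves, which gives a priori bounds for all the divided differences of $c\mapsto\eta_c$. The paper is organized as follows.
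\begin{itemize}
\item Section \ref{Sset} collects facts on the leaves and interpolates the map by straight lines, as in \cite{Mos}.
\item Section \ref{Sid} establishes the identity.
\item Sections \ref{Sfol} and \ref{Skam} prove Theorems \ref{Tfol} and \ref{Tkam}.
\item Section \ref{Sden}, which is independent of the others, proves Theorem \ref{Tden} by successive conjugations in the spirit of \cite{AK}.
\end{itemize}

\section{Invariant foliations and their interpolation}\label{Sset}

\subsection{The setting}
Until the end of Section \ref{Sfol}, $f$ and $\eta$ are as in Theorem \ref{Tfol}. The lift $F$ has a $C^{k+1}$ generating function $S$:
$$F(\theta,r)=(\Theta,R)\iff r=-\partial_1S(\theta,\Theta),\quad R=\partial_2S(\theta,\Theta),$$
and $b=-\partial_1\partial_2S$ is positive. We write $g_c(\theta)=F_1(\theta,\eta_c(\theta))$ and denote by $\rho(c)$ the rotation number of $g_c$. A parameter $c$, or its leaf, is called {\em rational} if $\rho(c)$ is rational. The notation $A\asymp B$ means that $A/B$ lies between two positive constants.

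By Birkhoff's theorem (see \cite{Her}), an essential invariant circle of a symplectic twist map is a Lipschitz graph, with a Lipschitz constant controlled by the twist and the $C^1$ norm of the map. Hence $\eta_c$ is Lipschitz and $g_c$ is increasing and biLipschitz, locally uniformly in $c$. At a point $z=(\theta,\eta_c(\theta))$ put
$$\hat\sigma(z)=\limsup_{h\downarrow0}\frac{\eta_c(\theta+h)-\eta_c(\theta)}{h}.$$
This is a locally bounded Borel function. As $f$ is $C^1$ and preserves the orientation, $Df(z)$ sends $(1,\hat\sigma(z))$ to a positive multiple of $(1,\hat\sigma(f(z)))$.

\subsection{Rational leaves}
The next lemma is due to Arnaud \cite{Arn} and Arnaud--Zavidovique \cite[Theorem 3.1]{AZ} for foliations of the whole annulus. We include a proof for the local case.

\begin{lemma}\label{Lrat}
The function $\rho$ is continuous and strictly increasing, so rational parameters are dense. If $c$ is rational, then $\eta_c$ is $C^k$, and $(\eta_{c'}-\eta_c)/(c'-c)$ converges uniformly to a positive continuous function as $c'\to c$.
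\end{lemma}

\begin{proof}
The continuous family $g_c$ is strictly increasing in $c$. So $\rho$ is continuous and non-decreasing, and it takes each irrational value at most once \cite[\S11.1]{KH}. Suppose that $\rho=p/q$ on a nontrivial interval. In the corresponding sub-annulus, the recurrent points are the solutions of $g_c^q(\theta)=\theta+p$, and each vertical contains at most one. This contradicts Poincar\'e's recurrence theorem.

Let $\rho(c)=p/q$. Then $g_{c'}^q-\Id-p$ has the sign of $c'-c$, so $g_c^q=\Id+p$. In the frames $((1,\hat\sigma),(0,1))$, the matrix of $Df$ is upper triangular with three positive entries. The same then holds for $Df^q$. Hence the first coordinate of $F^q$ has positive derivative in $r$, and $\eta_c$ is $C^k$ by the implicit function theorem.

Use the coordinates $(\theta,w)$, $w=r-\eta_c(\theta)$. The map $G=F^q-(p,0)$ fixes every point of $\{w=0\}$, and its differential there is $\left(\begin{smallmatrix}1&s(\theta)\\0&1\end{smallmatrix}\right)$ with $s>0$. Let $d=\eta_{c'}-\eta_c$, say with $c'>c$. For every $N$, the differentials of $G^{\pm N}$ send $(1,d')$ to vectors with positive first coordinate. Therefore the Lipschitz constant of $d$ tends to $0$ as $c'\to c$.

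It follows that the triangle bounded by the vertical through $(\theta,0)$, its image by $G$ and the graph of $d$ has area $\frac12s(\theta)d(\theta)^2(1+o(1))$, uniformly in $\theta$. This area does not depend on $\theta$, because $G$ preserves the area of each region $\{\theta_1<\theta<\theta_2,\ 0<w<d\}$. Since $\int_\T d=c'-c$, we get $d/(c'-c)\to s^{-1/2}/\int_\T s^{-1/2}$.
\end{proof}

\subsection{Interpolation by straight lines}
Let $\Sigma=[0,1]\times\T$. On $\Sigma\times\R$, with coordinates $(t,x,v)$, we consider the free motion
$$X=\partial_t+v\,\partial_x .$$
The $C^k$ diffeomorphisms
$$\Pi_0(x,v)=(x,-\partial_1S(x,x+v)),\qquad \Pi_1(x,v)=(x,\partial_2S(x-v,x))$$
identify the slices $t=0$ and $t=1$ with $\A$. With these identifications, the time-one map $(x,v)\mapsto(x+v,v)$ is $f$.

The leaf $\Gamma_c$ sweeps out the graph of a function $v_c:\Sigma\to\R$, defined by
$$v_c\big(t,(1-t)\theta+tg_c(\theta)\big)=g_c(\theta)-\theta.$$
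This function is Lipschitz, locally uniformly in $c$, and satisfies $\partial_tv_c+v_c\partial_xv_c=0$. It is continuous and strictly increasing in $c$, as the leaves are disjoint. Define $\gamma(\theta,v)=c$ when $v=v_c(0,\theta)$. Then
\begin{equation}\label{Egamma}
v=v_c(t,x)\iff\gamma(x-tv,v)=c.
\end{equation}

Let $\sigma(t,x,v)$ be the upper right derivative of $v_c(t,\cdot)$ at $x$, for $c$ as in \eqref{Egamma}. Along an orbit of $X$ we have $\sigma(t)=\sigma(0)/(1+t\sigma(0))$. So $\sigma$ is locally bounded and solves the Riccati equation $X\sigma=-\sigma^2$. We put
$$Y=\partial_x+\sigma\,\partial_v .$$

\begin{notas}
We set
$$\beta(t,x,v)=b(x-tv,x+(1-t)v),\qquad W(t,x,v,v')=\int_{v'}^v\beta(t,x,s)\,ds.$$
Then $X\beta=0$, and $\beta\,dx\,dv$ is the area form of $\A$ at $t=0$ and $t=1$. For a function $G(t,x,v,v')$, we abbreviate $G(t,x,v,v_c(t,x))$ to $G(v_c)$. Subscripts $t,x,v,v'$ denote partial derivatives.
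\end{notas}

At both $t=0$ and $t=1$, the function $W(v_c)$ is identified with $r-\eta_c(x)$. Conservation of area gives, for every $t$,
\begin{equation}\label{Emass}
\int_\T W(t,x,v_c,v_{c'})\,dx=c-c'.
\end{equation}

\begin{lemma}\label{Lint}
Let $d=v_{c'}-v_c$, for $c\ne c'$ in a compact subinterval of $J$.
\begin{enumerate}
\item We have $d(t,\theta+tv_c(0,\theta))\asymp d(0,\theta)$ and $d(1,\theta)\asymp d(0,\theta)$, with uniform constants.
\item If $c$ is rational, then $v_c$ is $C^k$, and $d/(c'-c)$ converges uniformly on $\Sigma$ to a positive continuous function as $c'\to c$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\theta=x-tv_c(t,x)$ and $\theta'=x-tv_{c'}(t,x)$. Then $\theta-\theta'=t\,d(t,x)$, and therefore
$$d(0,\theta')=d(t,x)\Big(1-t+t\,\frac{g_c(\theta)-g_c(\theta')}{\theta-\theta'}\Big).$$
With Lemma \ref{Lrat}, this gives (2). Exchanging $c$ and $c'$ gives the first part of (1). Finally, $d(0,\cdot)$ and $d(1,\cdot)$ are both comparable to $\eta_{c'}-\eta_c$.
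\end{proof}

\section{An integral identity}\label{Sid}

Let $L=\log|W|$. We first observe that $X$ removes the singularity of $L(v_c)$. Write
$$W=(v-v')Q,\quad\int_{v'}^v\beta_x\,ds=(v-v')Q_1,\quad\int_{v'}^v(v-s)\beta_x\,ds=(v-v')^2Q_2,$$
where $Q>0$ is $C^{k-1}$ and $Q_1,Q_2$ are $C^{k-2}$. Let $c$ be rational. From $X\beta=0$ and $Xv_c=(v-v_c)\partial_xv_c$ we obtain
\begin{equation}\label{EXL}
X\big(L(v_c)\big)=A(v_c)-B(v_c)\,\partial_xv_c,\qquad A=\frac{(v-v')Q_2}{Q},\quad B=\frac{\beta(t,x,v')}{Q}.
\end{equation}
Moreover,
$$A_v=\frac{Q_1}{Q}-\frac{\beta(t,x,v)Q_2}{Q^2},\qquad L_{v'}=-\frac{B}{v-v'}.$$
Thus $A,A_v,B,B_v$ are $C^{k-2}$, including on $\{v=v'\}$. The first derivatives of $L$ are $C^{k-2}$ outside $\{v=v'\}$.

Fix a smooth even function $\chi$, non-increasing on $[0,\infty)$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. A {\em cut-off} is a function $\psi=\chi(W(v_{\bar c})/\delta)$, where $\bar c$ is rational and $\delta>0$ is so small that the support of $\psi$ is compact in the foliated region. It is of class $C^2$.

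\begin{propos}\label{Pid}
Let $c_0,\dots,c_n$ be distinct rational parameters, and let $\psi$ be a cut-off equal to $1$ near the graphs of the $v_{c_j}$. For real numbers $\kappa_j$, put
$$Z=\sum_j\kappa_jL(v_{c_j}),\qquad\varphi=XZ.$$
Then, with all integrals taken for $dt\,dx\,dv$,
\begin{equation}\label{Eid}
\int\psi\,(YZ-\varphi_v)^2+\int\varphi\,(\psi_xZ_v-\psi_vZ_x)=\int\psi\,\varphi_v^2+\int(X\psi)\,Z_v\,YZ.
\end{equation}
\end{propos}

\begin{proof}
By \eqref{EXL}, $\varphi$ and $\varphi_v$ are $C^1$. Outside the graphs of the $v_{c_j}$, the function $Z$ is $C^2$, with $XZ_x=\varphi_x$ and $XZ_v=\varphi_v-Z_x$. The Riccati equation gives
$$X(YZ)=Y\varphi-\sigma\,YZ,\qquad XZ_v=\varphi_v-YZ+\sigma Z_v.$$
Since $Z_v\,Y\varphi=Z_v\varphi_x+(YZ-Z_x)\varphi_v$, it follows that
\begin{equation}\label{Epoint}
X(Z_v\,YZ)=-(YZ-\varphi_v)^2+\varphi_v^2+Z_v\varphi_x-Z_x\varphi_v.
\end{equation}

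Let $\Omega_\varepsilon$ be the union of the graphs of those $v_c$ for which $|c-c_j|>\varepsilon$ for all $j$. This set is invariant by $X$, and $X$ preserves $dx\,dv$. So $\int_{\Omega_\varepsilon}X(\psi Z_vYZ)$ is the difference of two boundary terms, at $t=1$ and $t=0$.

These two terms are equal. Indeed, both $\Pi_0$ and $\Pi_1$ identify $Z$ with $\hat Z=\sum\kappa_j\log|r-\eta_{c_j}|$, and $\psi$ with $\hat\psi=\chi((r-\eta_{\bar c})/\delta)$. They preserve $x$, so they transform $\psi Z_v\,YZ\,dx\,dv$ into the same expression $\hat\psi\hat Z_r(\hat Z_x+\hat\sigma\hat Z_r)\,dx\,dr$, integrated over the same set of leaves. By \eqref{Epoint},
$$\int_{\Omega_\varepsilon}\psi(YZ-\varphi_v)^2=\int_{\Omega_\varepsilon}\Big(\psi\varphi_v^2+(X\psi)Z_vYZ+\psi(Z_v\varphi_x-Z_x\varphi_v)\Big).$$

Let $\varepsilon\to0$. The left side converges monotonically, and only the last term on the right is singular. Near the graph of $v_{c_j}$, the function $Z-\kappa_j\log|v-v_{c_j}|$ is $C^2$, so this term has a simple pole in $v$. Its numerator is Lipschitz in $v$, because $\varphi_{xv}=\varphi_{vx}$ is continuous. By Lemma \ref{Lint}(2), the removed interval $[v_{c_j-\varepsilon},v_{c_j+\varepsilon}]$ is asymptotically symmetric about $v_{c_j}$, uniformly on $\Sigma$.

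The limit is therefore the principal value, which amounts to taking $Z_v$ and $Z_x$ in the sense of distributions. It equals
$$-\int Z\big((\psi\varphi_x)_v-(\psi\varphi_v)_x\big)=-\int Z(\psi_v\varphi_x-\psi_x\varphi_v)=\int\varphi\,(\psi_vZ_x-\psi_xZ_v).\qedhere$$
\end{proof}

\section{Proof of Theorem \ref{Tfol}}\label{Sfol}

\begin{notas}
The divided difference of a function $c\mapsto a_c$ at distinct nodes is
$$a[c_0,\dots,c_n]=\sum_j\kappa_ja_{c_j},\qquad\kappa_j=\prod_{i\ne j}(c_j-c_i)^{-1}.$$
We put $\ch=H^1(\Sigma)$ and $\cb=L^2([0,1];C^0(\T))$, and write $\|\cdot\|$ for $L^2$ norms. The inclusion $\ch\subset\cb$ is compact, since $\|R\|_\cb^2\le C\|R\|\,\|R\|_\ch$.
\end{notas}

We prove the following statement by induction on $n$.

\begin{propos}\label{Pind}
Let $n$ be an integer with $1\le n\le k-2$.
\begin{enumerate}
\item Every $c_*\in J$ has a neighbourhood on which the divided differences of order $n$ of $c\mapsto v_c$ are bounded in $\ch$.
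\item The function $\gamma$ is $C^n$, and $(\partial_v-t\partial_\theta)\gamma>0$ for all $t\in[0,1]$.
\end{enumerate}
\end{propos}

By \eqref{Egamma}, point (2) implies that $(t,x,c)\mapsto v_c(t,x)$ is $C^n$ with $\partial_cv_c>0$.

Fix $n$ and $c_*$, and assume the proposition for all smaller orders. We take distinct rational nodes $c_0,\dots,c_n$ in a small interval $I$ around $c_*$, and write
$$v_j=v_{c_j},\qquad v_*=v_{c_*},\qquad R=v[c_0,\dots,c_n].$$
A sequence of such tuples is {\em admissible} if all its nodes tend to $c_*$. We put
$$E=0\ \text{ if }n=1,\qquad E=1+\sum_{i=1}^{n-1}\big|\partial_xv[c_i,\dots,c_n]\big|\ \text{ if }n\ge2.$$
By induction, $\|E\|$ is bounded when $I$ is small enough.

\subsection{The leading terms}
Let $G(t,x,v,v')$ be $C^n$, and denote by $G[\,\cdots]$ its divided differences in $v'$. The chain rule for divided differences \cite{FL} reads
$$\big(G(v_c)\big)[c_0,\dots,c_n]=\sum_{l=1}^n\ \sum_{0=i_0<\dots<i_l=n}G[v_{i_0},\dots,v_{i_l}]\prod_{s=1}^l v[c_{i_{s-1}},c_{i_{s-1}+1},\dots,c_{i_s}].$$
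We isolate the term $l=1$, and then use Leibniz's rule:
\begin{align}
\big(G(v_c)\big)[c_0,\dots,c_n]&=G[v_0,v_n]\,R+G^\sharp,\label{Ech1}\\
\big(G(v_c)\partial_xv_c\big)[c_0,\dots,c_n]&=G(v_0)\,R_x+G[v_0,v_n]\,(\partial_xv_n)\,R+G^\flat,\label{Ech2}
\end{align}
where
$$G^\flat=G^\sharp\,\partial_xv_n+\sum_{i=1}^{n-1}\big(G(v_c)\big)[c_0,\dots,c_i]\ \partial_xv[c_i,\dots,c_n].$$
The remainders involve only divided differences of $v_c$ of order less than $n$, and they vanish if $n=1$. By induction, on compact sets of points $(t,x,v)$:
\begin{itemize}
\item $|G^\sharp|+|G^\flat|\le CE$;
\item along admissible sequences, $G^\sharp$ converges uniformly and $G^\flat$ converges weakly in $L^2$, to limits that do not depend on the sequence.
\end{itemize}
For the last assertion, note that the divided differences of lower order converge uniformly and are bounded in $\ch$, so their $x$-derivatives converge weakly. All this also applies to the first derivatives of $L$, on compact sets that avoid the graphs of the $v_c$ for $c$ between the nodes.

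\subsection{The a priori estimate}
Given a small $\delta>0$, choose a rational $\bar c$ close to $c_*$ and shrink $I$ so that $|W(t,x,v_c,v_{\bar c})|\le\delta/2$ for $c\in I$. Let $\psi$ be the corresponding cut-off, and let $Z=(L(v_c))[c_0,\dots,c_n]$.

\begin{lemma}\label{Lest}
If $\delta$ is small enough, independently of $n$, there is a constant $C$, independent of the nodes in $I$, such that
\begin{equation}\label{Eest}
\|R\|_\ch+\|\psi^{1/2}\,YZ\|\le C\big(\|R\|+\|E\|\big).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{EXL}, \eqref{Ech1} and \eqref{Ech2}, on the support of $\psi$ we have
$$\varphi=-B(v_0)R_x+O(|R|+E),\qquad\varphi_v=-B_v(v_0)R_x+O(|R|+E).$$
On the support of $d\psi$ we have
$$Z_v=O(|R|+E),\qquad Z_x=-\frac{B(v_0)}{v-v_0}\,R_x+O(|R|+E).$$
The constants in these error terms may depend on $\delta$ and $n$.

Insert these expansions in \eqref{Eid}, leaving its first integral as it is. Only two terms are quadratic in $R_x$. The first is on the left and the second on the right, and their coefficients at $(t,x)$ are
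$$\int\frac{-\psi_v\,B(v_0)^2}{v-v_0}\,dv\ \ge\ \frac1{C_0\delta},\qquad\qquad\int\psi\,B_v(v_0)^2\,dv\ \le\ C_0\delta.$$
Here $C_0$ does not depend on $\delta$ or $n$. The first inequality holds because $\int|\psi_v|\,dv=2$ and, on the support of $\psi_v$, the difference $v-v_0$ has the sign of $-\psi_v$ and has size comparable to $\delta$.

Fix $\delta$ with $(C_0\delta)^{-1}-C_0\delta\ge1$. Setting $e=\|R\|+\|E\|$, we get
$$\|\psi^{1/2}(YZ-\varphi_v)\|^2+\|R_x\|^2\le Ce\,(\|R_x\|+e).$$
This bounds $R_x$, then $\varphi_v$ and $YZ$. Finally $R_t=-(v_c\partial_xv_c)[c_0,\dots,c_n]$ is bounded by \eqref{Ech2}.
\end{proof}

From now on $\psi$ is fixed, and it is the same for all $n$.

\subsection{Limits of divided differences}
The term $\|R\|$ on the right of \eqref{Eest} will be removed by compactness. This uses the square integrability of $YZ$ near the leaf $c_*$.

Let $V=\{\psi=1\}\setminus\{v=v_*\}$. For $P\in\ch$, define a function on $V$ by
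$$DP=L_{v'}(v_*)\,P_x+\big(L_{xv'}(v_*)+\sigma L_{vv'}(v_*)+L_{v'v'}(v_*)\,\partial_xv_*\big)P,$$
and put
$$\ce=\{P\in\ch;\ DP\in L^2(V)\},\qquad\langle P\rangle(t)=\int_\T\beta(t,x,v_*)P(t,x)\,dx.$$
These objects do not depend on $n$.

\begin{lemma}\label{Lwr}
If $P,\tilde P\in\ce$, then $\tilde PP_x=P\tilde P_x$ almost everywhere.
\end{lemma}

\begin{proof}
We have $\tilde P\,DP-P\,D\tilde P=L_{v'}(v_*)(\tilde PP_x-P\tilde P_x)$. For almost every $(t,x)$, the left side is square integrable in $v$ near $v_*(t,x)$. The factor $L_{v'}(v_*)=-B(v_*)/(v-v_*)$ is not.
\end{proof}

Consider an admissible sequence, with associated functions $R^i$ and $Z^i$, and numbers $\lambda_i$ such that $R^i/\lambda_i$ is bounded in $L^2$. We allow two cases: either $\lambda_i=1$, and we put $\epsilon=1$, or $\lambda_i\to\infty$, and we put $\epsilon=0$. By \eqref{Eest}, a subsequence of $R^i/\lambda_i$ converges to some $P$, weakly in $\ch$ and strongly in $\cb$. We claim that
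\begin{equation}\label{Elim}
DP+\epsilon\,\Xi\in L^2(V),\qquad\langle P\rangle=\epsilon\,\nu,
\end{equation}
where the functions $\Xi$ and $\nu$ do not depend on the sequence, and $\Xi=0$, $\nu=1$ when $n=1$.

Indeed, $YZ$ is the divided difference of $L_x(v_c)+\sigma L_v(v_c)+L_{v'}(v_c)\partial_xv_c$. We apply \eqref{Ech1} and \eqref{Ech2}, noting that $\partial_xv_n\to\partial_xv_*$ weakly-$*$ in $L^\infty$. We find that $YZ^i/\lambda_i$ converges to $DP+\epsilon\Xi$ weakly in $L^2$ on compact subsets of $V$, where $\Xi$ is the limit of the remainders. This sequence is bounded in $L^2(V)$ by \eqref{Eest}, which proves the first assertion. For the second, take the divided difference of \eqref{Emass} with $c'=c_*$, and apply \eqref{Ech1} in the third variable of $W$.

\subsection{The case $n=1$}
Here $R>0$, and $\int_\T R\,dx\asymp1$ for every $t$ by \eqref{Emass}. Hence
$$\|R\|^2\le C\int_0^1\sup_xR\,dt\le C(1+\|R_x\|).$$
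With \eqref{Eest}, this shows that $R$ is bounded in $\ch$. Every limit $m$ along an admissible sequence is non-negative, belongs to $\ce$ and satisfies $\langle m\rangle=1$.

\begin{lemma}\label{Lpos}
One of these limits satisfies $m\asymp1$.
\end{lemma}

\begin{proof}
If $c_*$ is rational, take $c_0=c_*$ and apply Lemma \ref{Lint}(2).

Suppose that $c_*$ is irrational, and let $m$ be any limit. After extraction, there is a time $t_0$ at which $R^i(t_0,\cdot)$ converges uniformly to $m(t_0,\cdot)$. The latter function is continuous and is not identically zero. Put $x(\theta)=\theta+t_0v_*(0,\theta)$ and $m_0(\theta)=m(t_0,x(\theta))$. By Lemma \ref{Lint}(1), the zero set of $m_0$ is invariant by $g_{c_*}$.

The normalized areas between the leaves $c_0$ and $c_1$ are $f$-invariant. They converge to an invariant probability on $\Gamma_{c_*}$, whose image by $\theta\mapsto x(\theta)$ is $\beta(t_0,x,v_*)m(t_0,x)\,dx$. Its support thus has nonempty interior. For a circle homeomorphism with irrational rotation number, this support is the unique minimal set, which is either a Cantor set or the whole circle. So $g_{c_*}$ is minimal, and $m_0$ has no zero. Lemma \ref{Lint}(1) now gives $R^i\asymp1$ on $\Sigma$ for large $i$.
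\end{proof}

By Lemmas \ref{Lwr} and \ref{Lpos}, any $P\in\ce$ is the product of $m$ by a function of $t$. Therefore
\begin{equation}\label{Euniq}
P\in\ce\ \text{ and }\ \langle P\rangle=0\quad\Longrightarrow\quad P=0.
\end{equation}
In particular, $R^i\to m$ in $\cb$ along every admissible sequence. Each such sequence has a subsequence that converges uniformly at some time $t_0$ to a positive function. By Lemma \ref{Lint}(1), we conclude that
\begin{equation}\label{Ebilip}
R\asymp1\quad\text{on }\Sigma,\ \text{ for all nodes close enough to }c_*.
\end{equation}

\subsection{The case $n\ge2$}
Suppose that $\lambda_i=\|R^i\|\to\infty$ along an admissible sequence. The limit $P$ then satisfies $\|P\|=1$ and \eqref{Elim} with $\epsilon=0$. This contradicts \eqref{Euniq}. So $R$ is bounded in $L^2$, hence in $\ch$, for nodes close to $c_*$.

By \eqref{Elim} with $\epsilon=1$, the difference of two limits lies in $\ce$ and has $\langle\cdot\rangle=0$. It vanishes by \eqref{Euniq}. Thus $R$ has a limit in $\cb$ when the nodes tend to $c_*$.

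\subsection{End of the induction}
Now let $n\ge1$ be arbitrary again. Since $v_c$ is continuous in $c$ and rational parameters are dense, the bounds and the convergence obtained above extend to all distinct nodes. This proves Proposition \ref{Pind}(1).

As $c_*$ is arbitrary, the $n$-th difference quotients of $c\mapsto v_c\in\cb$ converge locally uniformly to a continuous map $c\mapsto N_c\in\cb$. This map is the $n$-th derivative of $c\mapsto v_c$.

By Fubini's theorem, for almost every $t$ and every $x$, the function $c\mapsto v_c(t,x)$ is locally of class $W^{n,2}$, with $n$-th derivative $N_c(t,x)$. It is locally biLipschitz by \eqref{Ebilip}, and its inverse is $v\mapsto\gamma(x-tv,v)$. The formula for the derivatives of an inverse function then gives, for almost every $t$,
$$(\partial_v-t\partial_\theta)^n\gamma=K_t$$
in the sense of distributions. Here, with $c=\gamma(\theta,v)$ and $x=\theta+tv$,
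$$K_t(\theta,v)=\frac1{N_c(t,x)}\ \text{ if }n=1,\qquad K_t(\theta,v)=-\frac{N_c(t,x)}{(\partial_cv_c(t,x))^{n+1}}+K^0_t(\theta,v)\ \text{ if }n\ge2.$$
The term $K^0$ involves only derivatives of lower order, so it is continuous in $(t,\theta,v)$ by induction.

The map $(\theta,v)\mapsto(t\mapsto K_t(\theta,v))$ is continuous with values in $L^2([0,1])$. This follows from the continuity of $c\mapsto N_c\in\cb$, dominated convergence and \eqref{Ebilip}. On the other hand,
$$(\partial_v-t\partial_\theta)^n\gamma=\sum_{i=0}^n\binom ni(-t)^i\,\partial_\theta^i\partial_v^{n-i}\gamma$$
is a polynomial in $t$. So there are polynomials $p_i$ such that
$$\partial_\theta^i\partial_v^{n-i}\gamma=\int_0^1p_i(t)K_t\,dt.$$
The right side is continuous, hence $\gamma$ is $C^n$. The positivity of $(\partial_v-t\partial_\theta)\gamma$ follows from \eqref{Ebilip}. Proposition \ref{Pind} is proved.

\medskip
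Since $\eta_c(\theta)=-\partial_1S(\theta,\theta+v_c(0,\theta))$, the function $\eta$ is $C^{k-2}$ and $\partial_c\eta=b\,\partial_cv_c>0$. The probability $\partial_c\eta_c\,d\theta$ is the projection of a limit of normalized areas between leaves, so it is invariant by $g_c$. Hence $h_c\circ g_c\circ h_c^{-1}$ preserves the Lebesgue measure, and it is a rotation. This proves Theorem \ref{Tfol}.\qed

\section{Proof of Theorem \ref{Tkam}}\label{Skam}

\subsection{Reminders}
The functions $U_c(\theta)=c\theta+u(\theta,c)$ are Lipschitz on $\R$ and satisfy
\begin{equation}\label{Ekam}
U_c(\theta)=\min_y\big(U_c(y)+S(y,\theta)\big)+\alpha(c).
\end{equation}
We use the following classical facts; see \cite{Mat}, \cite{Ban} and \cite[\S2]{AZ}.
\begin{enumerate}
\item[(a)] The function $\alpha$ is convex and $C^1$, and $\rho=\alpha'$ is onto. It takes each irrational value once. If it takes the value $p/q$ only once, there is an invariant graph with rotation number $p/q$.
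\item[(b)] An invariant graph with mean $c$ has rotation number $\rho(c)$. Invariant graphs with distinct rotation numbers are disjoint. If $f$ is $C^0$-integrable, then $U_c'=\eta_c$.
\item[(c)] Suppose that $\rho=p/q$ on $[a_1,a_2]$, and let $\ca\subset\R$ be the projection of the minimizing periodic orbits of type $(p,q)$. This set is nonempty, closed and $1$-periodic. For $c\in[a_1,a_2]$, the function $U_c$ is differentiable at each point of $\ca$, with a derivative independent of $c$.
\item[(d)] In the setting of (c), let $\theta_0$ lie in a gap $(y_-,y_+)$ of $\ca$, and let $\theta_{-j-1}$ realize the minimum in \eqref{Ekam} at $\theta_{-j}$. Then $\theta_{-jq}+jp$ converges to $y_-$ or to $y_+$.
\end{enumerate}

\subsection{Proof of $(1)\Rightarrow(2)$}
We first show that $\rho$ is injective. Otherwise $\rho=p/q$ on some $[a_1,a_2]$ with $a_1<a_2$, and $q\alpha(c)-pc$ is constant on this interval. Fix $c\in(a_1,a_2)$ and a gap $(y_-,y_+)$ of $\ca$. For a sequence as in (d), equation \eqref{Ekam} gives, for all $c'\in[a_1,a_2]$,
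$$U_{c'}(\theta_0)-U_{c'}(\theta_{-jq}+jp)\le U_c(\theta_0)-U_c(\theta_{-jq}+jp).$$
Let $G_\pm$ be the set of $\theta\in[y_-,y_+]$ such that $c'\mapsto U_{c'}(\theta)-U_{c'}(y_\pm)$ attains its maximum over $[a_1,a_2]$ at $c$. These two sets are closed, $G_\pm$ contains $y_\pm$, and they cover $[y_-,y_+]$ by (d). So they have a common point. Differentiating in $c'$ at this point, we get
$$\frac{d}{dc}\big(U_c(y_+)-U_c(y_-)\big)=0.$$

Thus, for $c\neq c'$ in $(a_1,a_2)$, the Lipschitz function $U_c-U_{c'}$ takes the same value at the two ends of every gap. By (c), its derivative vanishes on $\ca$. The integral of this derivative over a period is then $0$. But it is also $c-c'$, a contradiction.

By (a), there is now an invariant graph with each rational rotation number. Taking limits with Birkhoff's estimate, we get one for each real rotation number, hence one of mean $c$ for each $c$. These graphs are disjoint and locally equi-Lipschitz, and the area between two of them is the difference of their means. So they depend continuously on $c$. They tend to $\pm\infty$ with their rotation numbers, hence they foliate $\A$.

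\subsection{The other assertions}
If (2) holds, then $u(\theta,c)=\int_0^\theta(\eta_c-c)$ by (b), and Theorem \ref{Tfol} gives (3). The implication $(3)\Rightarrow(1)$ is clear.

We have $\Phi(\theta,\eta_c(\theta))=(h_c(\theta),c)$ and $h_c'=\partial_c\eta_c$. So $\Phi$ is an area preserving homeomorphism of class $C^{k-3}$, and it conjugates $f$ to $(x,c)\mapsto(x+\rho(c),c)$. If $k=\infty$, it is a smooth diffeomorphism, and it is exact because $\int_\T\eta_c=c$. Finally, differentiate $h_c\circ g_c=h_c+\rho(c)$ in $c$ and integrate against the invariant measure $h_c'\,d\theta$. This gives
$$\rho'(c)=\int_\T(h_c'\circ g_c)\,(\partial_cg_c)\,h_c'\,d\theta>0.\qed$$

\section{Proof of Theorem \ref{Tden}}\label{Sden}

We conjugate $T$ by maps supported in thinner and thinner towers of boxes. Each conjugacy stretches a horizontal segment by the factor $16$, but changes the dynamics only slightly in the $C^1$ topology.

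\subsection{A model isotopy}
Let $M_\tau=\left(\begin{smallmatrix}1&\tau\\0&1\end{smallmatrix}\right)$.

\begin{lemma}\label{Lmodel}
There is a constant $C$ with the following property. For every $\varepsilon>0$, there is a compactly supported isotopy $(\Psi_\tau)_{|\tau|\le3}$ of smooth area preserving diffeomorphisms of $\R^2$, piecewise smooth in $\tau$ and generated by vector fields $V_\tau$, such that:
\begin{enumerate}
\item $\Psi_{-3}=\Psi_3=\Id$, and $V_\tau=0$ for $|\tau|\le1$;
\item $\Psi_0(x,y)=(16x,y/16)$ on the unit disc;
\item $\|DV_\tau\|\le C$, and the upper right entry of $M_\tau\,DV_\tau\,M_\tau^{-1}$ has absolute value at most $\varepsilon$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a smooth even function $\zeta>-1$, supported in $(-2,2)$, equal to $16^{-2}-1$ on $[-1,1]$, and with zero integral. For $s\in[0,1]$, put
$$\xi_s=(1+s\zeta)^{-1/2},\qquad a(s,\tau)=\xi_s''(\tau)/\xi_s(\tau).$$
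The equation $\theta''=a(s,\tau)\theta$ has the solutions $\xi_s$ and $\xi_s\int_0^\tau\xi_s^{-2}$. They equal $1$ and $\tau$ for $|\tau|\ge2$. When $s=1$, they equal $16$ and $\tau/16$ for $|\tau|\le1$.

In the variables $(x,y)$ defined by $\theta=x+\tau y$ and $\theta'=y$, this equation is the linear system with Hamiltonian $-\frac12a(s,\tau)(x+\tau y)^2$. Its flow from $-2$ to $2$ is therefore the identity for every $s$. For $s=1$, its flow from $-2$ to $0$ is $(16x,y/16)$. The matrix of the system, conjugated by $M_\tau$, is $\left(\begin{smallmatrix}0&0\\a&0\end{smallmatrix}\right)$.

We now let $s$ depend slowly on $z=(x,y)$. With $\chi$ as in Section \ref{Sid} and $\mu>0$ small, put $s(z)=\chi(\mu\log|z|)$ for $|z|\ge1$ and $s(z)=1$ for $|z|\le1$. For $\lambda\in[0,1]$, let $\Psi_\tau^\lambda$ be the flow, starting at time $-2$, of the compactly supported Hamiltonian
$$-\tfrac12\,a(\lambda s(z),\tau)\,(x+\tau y)^2.$$
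It vanishes for $\lambda=0$ and for $|\tau|\le1$. Define
$$\Psi_\tau=\Id\ \text{ on }[-3,-2],\qquad\Psi_\tau=\Psi_\tau^1\ \text{ on }[-2,2],\qquad\Psi_\tau=\Psi_2^{3-\tau}\ \text{ on }[2,3].$$
Then (1) holds. So does (2) for small $\mu$, since $s=1$ on the disc of radius $e^{1/\mu}$.

To check (3) at $z_0\ne0$, rescale the plane by the factor $|z_0|$. This does not change the differentials of the vector fields. As $\mu\to0$, the function $s(|z_0|z)-s(z_0)$ tends to $0$ with all its derivatives on compact subsets of $\R^2\setminus\{0\}$, uniformly in $z_0$. On such sets, the rescaled vector fields and flows are thus $C^2$-close, in $(\lambda,\tau,z)$, to the linear ones with parameter $\lambda s(z_0)$. This gives (3) for $|\tau|\le2$. It also shows that the rescaled $\Psi_2^\lambda$ is $C^2$-close in $(\lambda,z)$ to the identity. Hence $DV_\tau$ tends uniformly to $0$ for $\tau\in[2,3]$.
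\end{proof}

Choose $\varepsilon_j\to0$ so slowly that, for large $j$, the corresponding isotopy $\Psi^j$ is supported in the open disc $\Delta_j$ of radius $2^j$. Below, $j\ge j_0$ with $j_0$ large.

\subsection{Towers and free times}
Let $\omega=\frac{\sqrt5-1}2$, so that $\|n\omega\|_\T\ge1/(3|n|)$ for $n\ne0$. Put $N_j=4^j$. For $|n|\le3N_j$, define
$$\iota_{j,n}(x,y)=T^n\Big(16^{-j}x,\ \omega+\frac{16^{-j}y}{N_j}\Big),\qquad B_{j,n}=\iota_{j,n}(\Delta_j).$$
The box $B_{j,n}$ lies in $\{\|\theta-n\omega\|_\T<e_j,\ |r-\omega|<32^{-j}\}$, where $e_j=4\cdot8^{-j}$. For a fixed $j$, these boxes are pairwise disjoint. Let
$$E_i=\bigcup_{|n'|\le3N_i}[n'\omega-2e_i,\,n'\omega+2e_i]\subset\T,\qquad E_\infty=\bigcup_{i\ge j_0}E_i.$$
We have $|E_i|\le C2^{-i}$, so we may assume $|E_\infty|\le\frac12$.

The two {\em windows} of level $j$ are $[-3N_j,-N_j)$ and $[N_j,3N_j)$. An integer $n$ in a window is {\em free} if $n\omega\notin E_i$ for $j_0\le i<j$. The box $B_{j,n}$ is then disjoint from all the boxes of lower levels.

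\begin{lemma}\label{Lfree}
An interval of length $\ell$ contained in a window of level $j$ contains $(1-|E_\infty|)\ell+o(N_j)$ free integers, uniformly as $j\to\infty$.
\end{lemma}

\begin{proof}
Let $i<j$. The set $\{l;\ \|l\omega\|_\T\le2e_i\}$ contains $0$, and its elements are at least $1/(12e_i)$ apart. If $n$ is in a window and $|n'|\le3N_i$, then $0<|n-n'|\le4N_j$. So at most $CN_iN_je_i\le C'2^{-i}N_j$ integers $n$ of the windows satisfy $n\omega\in E_i$.

The levels $i>i_0$ thus remove a proportion $O(2^{-i_0})$ of the integers, uniformly in $j$. The union of the $E_i$ with $i\le i_0$ is a fixed finite union of intervals, to which the unique ergodicity of the rotation applies. Let $j\to\infty$ and then $i_0\to\infty$.
\end{proof}

Define $\tau_j(n)$ for $|n|\le3N_j$ as follows. Put $\tau_j(n)=n/N_j$ for $|n|\le N_j$. For $n$ in a window, the increment $\tau_j(n+1)-\tau_j(n)$ is $0$ if $n$ is not free. If $n$ is free, it is $2$ divided by the number of free integers of that window. Then $\tau_j(\pm3N_j)=\pm3$, and Lemma \ref{Lfree} gives
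\begin{equation}\label{Etau}
0\le\tau_j(n+1)-\tau_j(n)\le\frac C{N_j},\qquad\max_n\Big|\tau_j(n)-\frac n{N_j}\Big|\longrightarrow0.
\end{equation}

\subsection{The map}
Let $K_j$ be equal to $\iota_{j,n}\circ\Psi^j_{\tau_j(n)}\circ\iota_{j,n}^{-1}$ on each $B_{j,n}$, and to the identity elsewhere. It is a smooth exact symplectic diffeomorphism. We have $K_jTK_j^{-1}=TP_j$, where
$$P_j=\iota_{j,n}\circ\Psi^j_{\tau_j(n+1)}\circ\big(\Psi^j_{\tau_j(n)}\big)^{-1}\circ\iota_{j,n}^{-1}\quad\text{on }B_{j,n}\text{ for free }n,$$
and $P_j=\Id$ elsewhere.

The linear part of $\iota_{j,n}$ is $16^{-j}\,{\rm diag}(1,N_j^{-1})\,M_{n/N_j}$. By Lemma \ref{Lmodel}(3) and \eqref{Etau}, the matrix
$$M_{n/N_j}\ D\Big(\Psi^j_{\tau_j(n+1)}\circ\big(\Psi^j_{\tau_j(n)}\big)^{-1}\Big)\ M_{n/N_j}^{-1}-\Id$$
is $O(1/N_j)$, and its upper right entry is $o(1/N_j)$. Conjugation by ${\rm diag}(1,N_j^{-1})$ multiplies this entry by $N_j$ and enlarges no other. Hence $P_j\to\Id$ in the $C^1$ topology. The closeness to the identity is uniform in $j\geq j_0$ when $j_0$ is large, because the error in Lemma \ref{Lfree} is at most $C2^{-j_0}N_j$ when all the levels $i\ge j_0$ are neglected.

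Put $H_j=K_{j_0}\circ\dots\circ K_j$ and $f_j=H_jTH_j^{-1}$. The map $P_j$ is supported in boxes on which $H_{j-1}=\Id$, so it commutes with $H_{j-1}$. Therefore $f_j=f_{j-1}P_j$, that is,
$$f_j=T\circ P_{j_0}\circ\dots\circ P_j.$$
The $P_j$ have disjoint supports, so $f_j$ converges in the $C^1$ topology to a map $f$. For large $j_0$, the maps $f_j$ and $f$ are symplectic twist maps, as $C^1$-close to $T$ as we wish.

\subsection{The foliation and its Denjoy leaf}
By Birkhoff's theorem, the $f_j$-invariant circles $\Gamma_c^j=H_j(\T\times\{c\})$ are equi-Lipschitz graphs. By exactness, $\Gamma_c^j$ has mean $c$.

If $c\ne\omega$, the sequence $H_j$ is eventually constant on a neighbourhood of $\T\times\{c\}$. So $\Gamma_c^j$ is eventually equal to a graph $\Gamma_c$, near which $f=f_j$ is smooth, and on which the rotation number is $c$. These graphs are strictly ordered and depend continuously on $c\ne\omega$. Their limits as $c\uparrow\omega$ and $c\downarrow\omega$ are ordered Lipschitz graphs with the same mean. They therefore coincide, and define an invariant graph $\Gamma_\omega$ with rotation number $\omega$. Thus $f$ is $C^0$-integrable, it is smooth outside $\Gamma_\omega$, and $\Gamma_\omega^j\to\Gamma_\omega$.

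Let $I_j=(-16^{-j},16^{-j})\times\{\omega\}$. By Lemma \ref{Lmodel}(2), $K_j(I_j)=I_{j-1}$. Hence $H_j(I_j)=I_{j_0-1}$ for all $j$. This fixed open arc lies in every $\Gamma_\omega^j$, so it lies in $\Gamma_\omega$. Its measure for the invariant probability of $f_j$ on $\Gamma_\omega^j$ is $2\cdot16^{-j}$.

A weak limit of these probabilities is an $f$-invariant probability on $\Gamma_\omega$ that vanishes on this arc. The restriction of $f$ to $\Gamma_\omega$ has an irrational rotation number and is not minimal, so it is a Denjoy counter-example.\qed

\end{document}
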